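\documentclass{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[An inverse BVP with integrable potentials]{Uniqueness for an inverse boundary value problem with integrable potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\geq3$, a non-negative potential $q\in L^1$ of the Schr\"odinger equation $-\Delta u+qu=0$ is determined by its Neumann-to-Dirichlet operator. This lowers the classical exponent $n/2$ to the optimal exponent $1$. The result extends to finite complex measures that do not charge polar sets and satisfy G{\aa}rding's inequality. For integrable potentials, it also holds with partial data if the inaccessible part of the boundary is flat or spherical.
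\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^n$, $n\geq3$, be a bounded Lipschitz domain, and let $L^1_+(\Omega)$ be the set of non-zero, non-negative elements of $L^1(\Omega)$. We ask how singular the potential $q$ in the Schr\"odinger equation
\begin{equation}
-\Delta u+qu=0\quad\text{in }\Omega
\end{equation}
may be if it is still to be recovered from boundary measurements.

We identify a function $q$ with the measure $q\dd x$ and set
\[
H^1_q(\Omega):=H^1(\Omega)\cap L^2(|q|),\qquad
a_q(u,v):=\int_\Omega\nabla u\cdot\nabla\bar v\dd x+\int u\bar v\dd q .
\]
Let $\Gamma\subseteq\partial\Omega$ be non-empty and relatively open. For $q\in L^1_+(\Omega)$ and $g\in L^2(\Gamma)$, there is exactly one $u^{(g)}_q\in H^1_q(\Omega)$ with
\begin{equation}\label{eq:neumann}
a_q(u^{(g)}_q,v)=\int_\Gamma g\bar v\dd s\quad\text{for all }v\in H^1_q(\Omega).
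\end{equation}
The measurements are described by the compact self-adjoint \emph{Neumann-to-Dirichlet operator}
\[
\Lambda_\Gamma(q):L^2(\Gamma)\to L^2(\Gamma),\qquad g\mapsto u^{(g)}_q|_\Gamma .
\]
We write $\Lambda(q)$ if $\Gamma=\partial\Omega$. Our main result is the following.

\begin{theorem}\label{th:L1}
Let $q_1,q_2\in L^1_+(\Omega)$ with $q_1\neq q_2$. Then $\Lambda(q_1)\neq\Lambda(q_2)$, and the difference of these operators has infinitely many non-zero eigenvalues.
\end{theorem}

The exponent $1$ cannot be lowered, as a variant of a counterexample of Greenleaf, Lassas and Uhlmann \cite{GLU} shows. Let $D$ be a ball with $\overline D\subset\Omega$ and $q:=1/\operatorname{dist}(\cdot,\partial D)$. This function lies in weak $L^1$, hence in $L^p$ for every $p<1$, and \eqref{eq:neumann} is still uniquely solvable. Every $u\in H^1_q(\Omega)$ has zero trace on $\partial D$, because $t^{-1}\int_{\{q>1/t\}}|u|^2\dd x\to0$ as $t\to0$. Testing \eqref{eq:neumann} with $\chi_Du^{(g)}_q$ gives $u^{(g)}_q=0$ in $D$. Thus $\Lambda(q)=\Lambda(q+\chi_D)$.

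The proof applies to a larger class. Let $q$ be a finite complex Borel measure on $\overline\Omega$ that vanishes on polar sets. Sobolev functions are evaluated through their quasi-continuous representatives. These are defined on $\overline\Omega$ up to a polar set, and every $H^1$-convergent sequence has a subsequence that converges outside a polar set (see \cite{AH}). Hence $H^1_q(\Omega)$ is a Hilbert space. We call $q$ \emph{admissible} if \eqref{eq:neumann} with $g=0$ has only the trivial solution and G{\aa}rding's inequality
\begin{equation}\label{eq:garding}
\Re a_q(u,u)+C_0\int_\Omega|u|^2\dd x\geq c_0\Big(\int_\Omega|\nabla u|^2\dd x+\int|u|^2\dd|q|\Big)
\end{equation}
holds on $H^1_q(\Omega)$ for some $C_0\geq0$ and $0<c_0\leq1$. By the Fredholm alternative, $\Lambda_\Gamma(q)$ is then well defined. All elements of $L^1_+(\Omega)$ are admissible. Inequality \eqref{eq:garding} also holds for the sum of any non-negative measure of the above kind and a complex function in $L^{n/2}$ or in the Kato class. Theorem \ref{th:L1} is therefore a special case of the next statement.

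\begin{theorem}\label{th:main}
Let $q_1,q_2$ be admissible. If $\Lambda(q_1)-\Lambda(q_2)$ has finite rank, then $q_1=q_2$.
\end{theorem}

We also obtain a result for partial data. It covers, for example, a ball with an arbitrarily small dent and measurements on the dent alone.

\begin{theorem}\label{th:partial}
Let $\mathcal H$ be an open half-space or an open ball with $\Omega\subset\mathcal H$ and $\partial\mathcal H\not\subseteq\overline\Omega$, and let $\Gamma:=\partial\Omega\cap\mathcal H$. Let $q_1,q_2\in L^1(\Omega)$ be admissible. If $\Lambda_\Gamma(q_1)-\Lambda_\Gamma(q_2)$ has finite rank, then $q_1=q_2$.
\end{theorem}

The problem goes back to Calder\'on \cite{Cal}. For $n\geq3$, the method of Sylvester and Uhlmann \cite{SU} gives uniqueness for bounded potentials. Lavine and Nachman \cite{Nac} extended this to $L^{n/2}$; a proof can be found in \cite{DKS}. Chanillo \cite{Cha} treated potentials with small Fefferman--Phong norm, and Bombach \cite{Bom} the Kato class for $n=3$. Conormal singularities were studied in \cite{GLU}, and Caro and Garc\'ia \cite{CG} added bounded surface densities to $L^{n/2}$. In the plane, C\^arstea and Wang \cite{CW} recently reached every exponent $p>1$. For the parallel question about rough conductivities, see \cite{HT,CJLT,Holder,Border} and the counterexample in \cite{OAI2}. An infinite rank statement for regular conductivities appears in \cite{Random}.

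The exponent $n/2$ is the scale-invariant one, and it is the threshold for unique continuation (Jerison and Kenig \cite{JK}, Koch and Tataru \cite{KT}). Theorem \ref{th:L1} shows that it is not the threshold for the inverse problem. For instance, the theorem applies to $\sum_j2^{-j}|x-x_j|^{-\alpha}$ with $2<\alpha<n$ and a dense sequence $(x_j)$, which is not form bounded with respect to $-\Delta$ on any open set. We know of no earlier uniqueness theorem for all non-negative $L^p$ potentials with any $p<n/2$.

For partial data, Harrach and Ullrich \cite{HU} showed that two bounded positive potentials can be distinguished on any boundary part near which they are ordered and different. Kenig, Sj\"ostrand and Uhlmann \cite{KSU} used data on a front and a back face, and Chung and Tzou \cite{CT} proved a result of this type in $L^{n/2}$. The geometry of Theorem \ref{th:partial} and the reflection in its proof are due to Isakov \cite{Isa}, who considered bounded potentials. Recent preprints give local uniqueness near a strictly convex boundary point for $n=3$ \cite{UW}, and uniqueness for smooth metrics and conductivities from an arbitrary boundary part \cite{OAI1}. We do not settle the case of integrable potentials with arbitrary $\Omega$ and $\Gamma$, except when they agree and are bounded near the boundary (Corollary \ref{cor:collar}).

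The classical argument needs a bound for the inverse of the operator $e^{-\tau x_1}(-\Delta+q)e^{\tau x_1}$ for large $\tau$. We do not prove such a bound. We show instead that it holds outside a subspace of dimension $o(\tau^{n-2})$. On the other hand, about $\tau^{n-2}$ essentially independent harmonic functions grow like $e^{\tau x_1}$. Most of them can thus be corrected to solutions, and we recover the Fourier transform of $q_1-q_2$ as a trace over all of them. We use H\"ahner's periodic setting \cite{Hah}, the norms of Haberman and Tataru \cite{HT}, eigenvalue counting in the style of Birman and Schwinger, and Kaufman's averaging over projections \cite{Kau}. Exceptional subspaces of fixed finite dimension occur in the work of Harrach, Pohjola and Salo \cite{HPS}.

In Section \ref{sec:proof}, we state three lemmas and derive Theorem \ref{th:main} from them. The lemmas are proved in Sections \ref{sec:gluing}, \ref{sec:cgo} and \ref{sec:herglotz}. Section \ref{sec:partial} deals with partial data.

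\section{The proof of Theorem \ref{th:main}}\label{sec:proof}

After a dilation, $\overline\Omega$ lies in the open unit ball $B$. Let $Q:=(-\pi,\pi)^n$, and fix $\chi\in C_c^\infty(Q)$ with $\chi=1$ near $\overline B$. We write $x=(x_1,x')$ and denote the norms of $L^2(Q)$ and $L^2(m)$ by $\|\cdot\|$ and $\|\cdot\|_m$, and the Hilbert--Schmidt norm by $\|\cdot\|_\HS$.

By a \emph{potential on $Q$} we mean a finite complex measure that is supported in $\overline B$, vanishes on polar sets, and satisfies \eqref{eq:garding} with $Q$ in place of $\Omega$. Every admissible measure is a potential on $Q$. Let $\mathcal S(q)$ be the space of all $u\in H^1_q(Q)$ such that
\begin{equation}\label{eq:solution}
\int_Q\nabla u\cdot\nabla\bar v\dd x+\int u\bar v\dd q=0
\end{equation}
for all $v\in H^1_q(Q)$ with compact support in $Q$. The data enter only through the following lemma.

\begin{lemma}\label{lem:gluing}
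Under the assumptions of Theorem \ref{th:main}, there are a subspace $\mathcal S'\subseteq\mathcal S(q_1)$ of finite codimension and a linear map $J:\mathcal S'\to\mathcal S(q_2)$ with $Ju=u$ in $Q\setminus\overline B$.
\end{lemma}

The functions $e_k:=(2\pi)^{-n/2}e^{ik\cdot x}$ with $k\in\mathbb L:=\mathbb Z^n+(\frac12,0,\dots,0)$ form an orthonormal basis of $L^2(Q)$. Let $H^1_\#$ be the space of all $w=\sum\hat w_ke_k$ with $\sum|k|^2|\hat w_k|^2<\infty$. It contains all $H^1$-functions with compact support in $Q$. Let $V_q:=H^1_\#\cap L^2(|q|)$. For $\tau\geq1$ and $w,\phi\in H^1(Q)$, set
\[
b_\tau(w,\phi):=\int_Q\nabla(e^{\tau x_1}w)\cdot\nabla(e^{-\tau x_1}\bar\phi)\dd x .
\]
Given $h\in L^2(|q|)$, we look for $w\in V_q$ with
\begin{equation}\label{eq:corrector}
b_\tau(w,\phi)+\int(w+h)\bar\phi\dd q=0\quad\text{for all }\phi\in V_q.
\end{equation}
If $e^{\tau x_1}h$ is harmonic in $\R^n$, then $b_\tau(h,\phi)=0$ for compactly supported $\phi$, so that \eqref{eq:corrector} implies $e^{\tau x_1}(h+w)\in\mathcal S(q)$.

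\begin{lemma}\label{lem:cgo}
Let $q$ be a potential on $Q$, $m:=|q|$ and $0<\eps\leq c_0/4$. There is a Borel set $E$ with $m(E)\leq\eps^2$ such that the following holds. For all large $\tau$, there are a linear map $R_\tau:L^2(m)\to V_q$ and subspaces $F_\tau\subseteq L^2(m)$, $W_\tau\subseteq V_q$, whose codimensions are $o(\tau^{n-2})$ as $\tau\to\infty$, with these properties.
\begin{enumerate}
\item[(a)] $\|R_\tau h\|_m\leq16c_0^{-1}\big(\eps\|h\|_m+\|\chi_Eh\|_m\big)$ for all $h\in L^2(m)$.
\item[(b)] If $h\in F_\tau$, then $w=R_\tau h$ solves \eqref{eq:corrector}.
\item[(c)] If $h\in L^2(m)$ and $w\in W_\tau$ solves \eqref{eq:corrector}, then $w=R_\tau h$.
\end{enumerate}
\end{lemma}

Let $\Sigma$ be the unit sphere of $\R^{n-1}$. For $\varphi\in L^2(\Sigma)$, we define the Herglotz wave
\begin{equation}\label{eq:U}
U_\tau\varphi(x):=\int_\Sigma e^{i\tau\omega\cdot x'}\varphi(\omega)\dd\omega .
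\end{equation}
Then $e^{\tau x_1}U_\tau\varphi$ is harmonic. For a finite measure $m\geq0$ and a Borel set $E$, the operator $U_\tau:L^2(\Sigma)\to L^2(m)$ satisfies
\begin{equation}\label{eq:UHS}
\|\chi_EU_\tau\|_\HS^2=|\Sigma|\,m(E).
\end{equation}
The third lemma says that $o(\tau^{n-2})$ dimensions contribute nothing to this norm in the limit.

\begin{lemma}\label{lem:herglotz}
Let $m\geq0$ be a finite measure on $\overline B$ that vanishes on polar sets. After a suitable rotation of the coordinates, $U_\tau:L^2(\Sigma)\to L^2(m)$ satisfies
\[
\lim_{\tau\to\infty}\|U_\tau P_\tau\|_\HS=0
\]
for every family of orthogonal projections $P_\tau$ with $\rank P_\tau=o(\tau^{n-2})$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
We choose the coordinates according to Lemma \ref{lem:herglotz} for $m=|q_1|+|q_2|$. Fix $\xi\in\R^{n-1}$, a bounded measurable function $\beta$ on $\Sigma$ and a small $\eps>0$. Let $R^j_\tau,F^j_\tau,W^j_\tau$ be given by Lemma \ref{lem:cgo} for $q_j$, $j=1,2$. Constants $C$ do not depend on $\tau$ or $\eps$.

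\emph{Step 1: Pairs of solutions.} Let $\varphi\in L^2(\Sigma)$ and $h:=U_\tau\varphi$. We impose three linear conditions on $\varphi$.

The first is $h\in F^1_\tau$. Then $w_1:=R^1_\tau h$ solves \eqref{eq:corrector} for $q_1$, and $u_1:=e^{\tau x_1}(h+w_1)$ belongs to $\mathcal S(q_1)$.

The second is $u_1\in\mathcal S'$. Then we can set $u_2:=Ju_1$ and $w_2:=e^{-\tau x_1}u_2-h$. Since $w_2=w_1$ outside $\overline B$, we have $w_2\in V_{q_2}$. We claim that $w_2$ solves \eqref{eq:corrector} for $q_2$. Let $\phi\in V_{q_2}$. For the test function $\chi\phi$, the equation follows from $u_2\in\mathcal S(q_2)$. The function $(1-\chi)\phi$ vanishes near $\overline B$ and lies in $V_{q_1}$, so that
\[
b_\tau(w_2,(1-\chi)\phi)=b_\tau(w_1,(1-\chi)\phi)=0.
\]
This proves the claim.

The third condition is $w_2\in W^2_\tau$. By Lemma \ref{lem:cgo}(c), it implies $w_2=R^2_\tau h$.

The three conditions define a subspace $\mathcal C_\tau\subseteq L^2(\Sigma)$. Since $n\geq3$, its codimension is $o(\tau^{n-2})$.

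\emph{Step 2: An operator identity.} Let $v$ be harmonic in $\R^n$. We test the equations for $u_1$ and $u_2$ with $\overline{\chi v}$. Since $u_1-u_2$ is supported in $\overline B$, we obtain
\begin{equation}\label{eq:green}
\int u_1v\dd q_1-\int u_2v\dd q_2=\int_Q(u_1-u_2)\,\Delta(\chi v)\dd x=0.
\end{equation}
For $\omega\in\Sigma$, we apply this to $v=e^{-\tau x_1}z_\omega$, where
\[
z_\omega(x):=\exp\big((\tau-|\tau\omega+\xi|)x_1-i(\tau\omega+\xi)\cdot x'\big).
\]
Note that $|z_\omega|\leq e^{|\xi|}$ on $\overline B$. Define
\[
T_j:L^2(|q_j|)\to L^2(\Sigma),\qquad (T_jf)(\omega):=\beta(\omega)\int fz_\omega\dd q_j .
\]
Then $\|T_j\|_\HS\leq C$. Let $U_j$ denote $U_\tau$ as an operator into $L^2(|q_j|)$. Identity \eqref{eq:green} states that
\begin{equation}\label{eq:identity}
A_\tau:=T_1U_1-T_2U_2\quad\text{equals}\quad T_2R^2_\tau U_2-T_1R^1_\tau U_1\quad\text{on }\mathcal C_\tau .
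\end{equation}
Both operators are bounded, so they agree on the closure of $\mathcal C_\tau$.

\emph{Step 3: Taking the trace.} Let $P_\tau$ be the orthogonal projection onto $\mathcal C_\tau^\perp$. By Lemma \ref{lem:cgo}(a) and \eqref{eq:UHS}, we have $\|R^j_\tau U_j\|_\HS\leq C\eps$, where the target space is $L^2(|q_j|)$. We write $A_\tau=A_\tau(I-P_\tau)+A_\tau P_\tau$ and use \eqref{eq:identity} in the first term. This gives
\[
|\tr A_\tau|\leq\sum_{j=1}^2\|T_j\|_\HS\big(\|R^j_\tau U_j\|_\HS+\|U_jP_\tau\|_\HS\big)\leq C\eps+o(1)
\]
by Lemma \ref{lem:herglotz}. As $A_\tau$ does not depend on $\eps$, it follows that $\tr A_\tau\to0$.

On the other hand, $T_j$ and $U_j$ are Hilbert--Schmidt integral operators. Hence
\begin{equation}\label{eq:trace}
\tr A_\tau=\int_\Sigma\beta(\omega)\int e^{i\tau\omega\cdot x'}z_\omega(x)\dd(q_1-q_2)(x)\dd\omega .
\end{equation}
Since $|\tau\omega+\xi|-\tau\to\omega\cdot\xi$, we conclude that
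\[
\int_\Sigma\beta(\omega)\,\Phi(\omega\cdot\xi,\xi)\dd\omega=0,\quad\text{where}\quad
\Phi(s,\xi):=\int e^{-sx_1-i\xi\cdot x'}\dd(q_1-q_2)(x).
\]
The function $\beta$ was arbitrary, so $\Phi(\omega\cdot\xi,\xi)=0$ for all $\omega\in\Sigma$. If $\xi\neq0$, the numbers $\omega\cdot\xi$ fill an interval of positive length, because $n\geq3$. The entire function $\Phi(\cdot,\xi)$ therefore vanishes identically. Taking $s\in i\R$ and using continuity at $\xi=0$, we see that the Fourier transform of $q_1-q_2$ is zero.
\end{proof}

\section{Gluing of solutions}\label{sec:gluing}

Replacing a solution inside $\Omega$ by another one with the same Cauchy data is a standard device. We give the details because the energy spaces of $q_1$ and $q_2$ may differ, and we include the case of partial data.

Let either $\mathcal H=\R^n$ and $q_1,q_2$ be admissible measures, or let $\mathcal H,q_1,q_2$ be as in Theorem \ref{th:partial}. In both cases, $\Gamma=\partial\Omega\cap\mathcal H$. Let $\mathcal O\supset\overline\Omega$ be open and such that $\mathcal D:=\mathcal O\cap\mathcal H$ is bounded. By a \emph{test function} we mean an element of $H^1(\mathcal D)$ that vanishes outside a compact subset of $\mathcal O$. A \emph{$q$-solution} is a function $u\in H^1_q(\mathcal D)$ that satisfies \eqref{eq:solution}, with $\mathcal D$ in place of $Q$, for all test functions in $L^2(|q|)$. Lemma \ref{lem:gluing} is the case $\mathcal H=\R^n$, $\mathcal O=Q$ of the following statement.

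\begin{lemma}\label{lem:gluing2}
Suppose that $\Lambda_\Gamma(q_1)-\Lambda_\Gamma(q_2)$ has finite rank. On a subspace of finite codimension in the space of $q_1$-solutions, there is a linear map $u_1\mapsto u_2$ into the $q_2$-solutions with $u_2=u_1$ in $\mathcal D\setminus\overline\Omega$.
\end{lemma}

\begin{proof}
Integration by parts shows that a function in $H^1(\Omega)$ with zero trace on $\Gamma$ extends by zero to an element of $H^1(\mathcal D)$.

Let $u_1$ be a $q_1$-solution. For a test function $v$, set
\[
\ell(v):=-\int_{\mathcal D\setminus\overline\Omega}\nabla u_1\cdot\nabla\bar v\dd x .
\]
If $v|_\Gamma=0$, then $v-\chi_\Omega v$ is a test function that vanishes $|q_1|$-almost everywhere, and so $\ell(v)=0$. Every element of $H^1(\Omega)$ extends boundedly to a test function. We may thus regard $\ell$ as a bounded antilinear functional on $H^1(\Omega)$ that annihilates the functions with zero trace on $\Gamma$. By the Hahn--Banach theorem, $\ell$ lies in the closure $\mathcal N$ of $L^2(\Gamma)$ in the antidual of $H^1(\Omega)$.

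For $\ell\in\mathcal N$, let $N_j\ell\in H^1_{q_j}(\Omega)$ be the solution of $a_{q_j}(N_j\ell,v)=\ell(v)$ for all $v\in H^1_{q_j}(\Omega)$. The map
\[
\mathcal N\to L^2(\Gamma),\qquad\ell\mapsto(N_1\ell-N_2\ell)|_\Gamma
\]
is continuous and has finite rank on the dense subspace $L^2(\Gamma)$. Hence it has finite rank on $\mathcal N$.

We restrict to those $u_1$ whose functional $\ell$ lies in the kernel of this map. The equation for $u_1$ gives $u_1|_\Omega=N_1\ell$. Set $u_2:=N_2\ell$ in $\Omega$ and $u_2:=u_1$ in $\mathcal D\setminus\overline\Omega$. The traces on $\Gamma$ agree, so $u_2\in H^1_{q_2}(\mathcal D)$. For every test function $v\in L^2(|q_2|)$,
\[
\int_{\mathcal D}\nabla u_2\cdot\nabla\bar v\dd x+\int u_2\bar v\dd q_2=a_{q_2}(N_2\ell,v)-\ell(v)=0.\qedhere
\]
\end{proof}

\section{Exponentially growing solutions}\label{sec:cgo}

In the first two lemmas, $m\geq0$ is a finite measure on $\overline B$ that vanishes on polar sets. We begin by removing a set of small mass. If $m=|q|\dd x$, one can simply take for $K$ the set where $|q|$ is below a large constant.

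\begin{lemma}\label{lem:split}
For every $\delta>0$, there are a Borel set $K\subseteq\overline B$ with $m(\overline B\setminus K)\leq\delta$ and a function $\eta$ with $\eta(t)\to0$ as $t\to\infty$, such that
\begin{gather}
\int_K\int_K|x-y|^{2-n}\dd m(x)\dd m(y)<\infty,\label{eq:energy}\\
\|\chi_Kw\|_m^2\leq\eta(t)\big(\|\nabla w\|^2+t^2\|w\|^2\big)\quad\text{for }w\in H^1(Q),\ t\geq1.\label{eq:formsmall}
\end{gather}
\end{lemma}

\begin{proof}
Let $G_t$, $t\geq0$, be the decaying fundamental solution of $t^2-\Delta$ in $\R^n$. Then $0<G_t\leq G_0=c_n|x|^{2-n}$, and $G_t(x)$ decreases to zero as $t\to\infty$ for $x\neq0$. The superharmonic function $G_0*m$ is finite outside a polar set, hence $m$-almost everywhere. Wherever it is finite, $G_t*m\to0$ by dominated convergence. By Egorov's theorem, there is a set $K$ with $m(\overline B\setminus K)\leq\delta$ on which $G_0*m$ is bounded and for which $\eta_0(t):=\sup_KG_t*m\to0$. This gives \eqref{eq:energy}.

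Let $w\in C_c^\infty(\R^n)$. We pair $w$ with the measure $\chi_Kw\,m$ and use the Cauchy--Schwarz inequality on the Fourier side:
\[
\|\chi_Kw\|_m^4\leq\int_{\R^n}\big(|\nabla w|^2+t^2|w|^2\big)\dd x\int_K\int_KG_t(x-y)|w(x)||w(y)|\dd m(x)\dd m(y).
\]
By Schur's test, the double integral is at most $\eta_0(t)\|\chi_Kw\|_m^2$. The resulting bound extends to $H^1(\R^n)$ by density. Applying it to $\chi w$ yields \eqref{eq:formsmall}.
\end{proof}

For $w,\phi\in H^1_\#$, we have
\[
b_\tau(w,\phi)=\sum_{k\in\mathbb L}p(k)\hat w_k\overline{\hat\phi_k},\qquad p(k):=|k|^2-\tau^2-2i\tau k_1,
\]
and $\tau\leq|p(k)|\leq|k|^2+\tau^2$. For $M\geq1$, let $X$ be the span of the $e_k$ with $|k|\leq M\tau$, equipped with the Hilbert norm
\[
\|w\|_\tau^2:=\sum|p(k)||\hat w_k|^2 .
\]
The next lemma is the key estimate. The dimension of $X$ is of order $\tau^n$, but $m$ is small on all of $X$ except for $o(\tau^{n-2})$ dimensions.

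\begin{lemma}\label{lem:count}
Fix $M\geq1$ and $\eps>0$. There are subspaces $X^0\subseteq X$ of codimension $r(\tau)=o(\tau^{n-2})$ on which $\|w\|_m\leq\eps\|w\|_\tau$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $n$, $M$ and $m(\overline B)$. Let $1\leq d\leq(M^2+1)\tau$. If $|p(k)|\leq\tau d$, then $|k_1|\leq d$ and $||k|-\tau|\leq d$, so that $||k'|-\tau|\leq2d$. By comparing volumes, we find at most $Cd^2\tau^{n-2}$ such points $k\in\mathbb L$. Since $|p|\geq\tau$, a dyadic summation gives
\begin{equation}\label{eq:sum}
\sum_{|p(k)|\leq\tau d}\frac1{|p(k)|}\leq Cd\,\tau^{n-3}.
\end{equation}

Let $0<\delta<1$ and $\tau\geq1/\delta$, and take $K$ from Lemma \ref{lem:split}. Let $\Pi$ be the projection of $X$ onto the modes with $|p(k)|\leq\delta\tau^2$. We split the natural map $\iota:X\to L^2(m)$ as $\iota=\iota_1+\iota_2$, where
\[
\iota_1:=\iota\Pi+(1-\chi_K)\iota(I-\Pi),\qquad\iota_2:=\chi_K\iota(I-\Pi).
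\]
The functions $|p(k)|^{-1/2}e_k$ form an orthonormal basis of $X$, and $|e_k|\leq1$. We use \eqref{eq:sum} with $d=\delta\tau$ for the first term of $\iota_1$, and with $d=(M^2+1)\tau$ for the second. This gives
\[
\|\iota_1\|_\HS^2\leq C\delta\tau^{n-2}.
\]
Hence $\|\iota_1w\|_m\leq\frac\eps2\|w\|_\tau$ on a subspace of codimension at most $4C\eps^{-2}\delta\tau^{n-2}$.

For $w$ in the range of $I-\Pi$, we have
\[
\|\nabla w\|^2+\tau^2\|w\|^2\leq(M^2+1)\tau^2\|w\|^2\leq(M^2+1)\delta^{-1}\|w\|_\tau^2 .
\]
By \eqref{eq:formsmall}, it follows that $\|\iota_2\|\leq\eps/2$ for large $\tau$. The least possible codimension $r(\tau)$ thus satisfies $\limsup\tau^{2-n}r(\tau)\leq4C\eps^{-2}\delta$. Since $\delta$ was arbitrary, the assertion follows.
\end{proof}

On the remaining, high frequencies, $q$ need not be small. There we use G{\aa}rding's inequality.

\begin{proof}[Proof of Lemma \ref{lem:cgo}]
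Let $M:=2c_0^{-1/2}$, and let $Y$ be the space of all $y\in V_q$ with $\hat y_k=0$ for $|k|\leq M\tau$. Since $X$ consists of smooth functions, $V_q=X\oplus Y$. We write $w=w^\flat+w^\sharp$ for this decomposition.

For $y\in Y$, we have $\Re b_\tau(y,y)=\|\nabla y\|^2-\tau^2\|y\|^2$ and $\tau^2\|y\|^2\leq\frac{c_0}4\|\nabla y\|^2$. If $\tau^2\geq C_0$, then \eqref{eq:garding} yields
\begin{equation}\label{eq:high}
\Re\Big(b_\tau(y,y)+\int|y|^2\dd q\Big)\geq\frac{c_0}2\big(\|\nabla y\|^2+\|y\|_m^2\big).
\end{equation}
Take $K$ from Lemma \ref{lem:split} with $\delta=\eps^2$, and let $E:=\overline B\setminus K$. For large $\tau$, \eqref{eq:formsmall} gives
\begin{equation}\label{eq:highsmall}
\|\chi_Ky\|_m\leq\eps\|\nabla y\|\quad\text{for all }y\in Y.
\end{equation}

Let $\Theta:V_q\to V_q$ be the Fourier multiplier $p/|p|$ on $X$ and the identity on $Y$. It is bijective, preserves $\|\cdot\|_\tau$ on $X$, and satisfies $b_\tau(w,\Theta w)=\|w\|_\tau^2$ for $w\in X$. With $X^0$ from Lemma \ref{lem:count}, define
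\[
W_\tau:=(X^0\cap\Theta^{-1}X^0)\oplus Y,\qquad
\|w\|_W^2:=\|w^\flat\|_\tau^2+\|\nabla w^\sharp\|^2+\|w^\sharp\|_m^2 .
\]
This is a Hilbert space of codimension at most $2r(\tau)$ in $V_q$. For $w\in W_\tau$, both $\|w^\flat\|_m$ and $\|\Theta w^\flat\|_m$ are at most $\eps\|w^\flat\|_\tau$. In particular, $\|w\|_m\leq2\|w\|_W$.

Consider the bounded sesquilinear form
\[
\mathcal B(w,\phi):=b_\tau(w,\Theta\phi)+\int w\,\overline{\Theta\phi}\dd q
\]
on $W_\tau$. The form $b_\tau$ does not couple $X$ and $Y$. By \eqref{eq:high} and $\eps\leq c_0/4$,
\begin{align*}
\Re\mathcal B(w,w)&\geq(1-\eps^2)\|w^\flat\|_\tau^2+\frac{c_0}2\big(\|\nabla w^\sharp\|^2+\|w^\sharp\|_m^2\big)-2\eps\|w^\flat\|_\tau\|w^\sharp\|_m\\
&\geq\frac{c_0}4\|w\|_W^2 .
\end{align*}
For $h\in L^2(m)$ and $\phi\in W_\tau$, \eqref{eq:highsmall} gives
\[
\Big|\int h\,\overline{\Theta\phi}\dd q\Big|\leq\eps\|h\|_m\|\phi^\flat\|_\tau+\eps\|h\|_m\|\nabla\phi^\sharp\|+\|\chi_Eh\|_m\|\phi^\sharp\|_m .
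\]
By the Lax--Milgram theorem, exactly one $w=:R_\tau h\in W_\tau$ satisfies the equation in \eqref{eq:corrector} for all test functions in $\Theta W_\tau$, and
\[
\|R_\tau h\|_W\leq4c_0^{-1}\big(2\eps\|h\|_m+\|\chi_Eh\|_m\big).
\]
The estimate proves (a), and the uniqueness proves (c).

Finally, $\Theta W_\tau$ has a complement in $V_q$ of dimension at most $2r(\tau)$. Let $F_\tau$ be the set of all $h$ for which $R_\tau h$ also satisfies the equation for the test functions in this complement. These are at most $2r(\tau)$ linear conditions on $h$, which proves (b).
\end{proof}

\section{Herglotz waves}\label{sec:herglotz}

\begin{proof}[Proof of Lemma \ref{lem:herglotz}]
For $l\in\mathbb N$, let $K_l$ be given by Lemma \ref{lem:split} with $\delta=1/l$. For $z\in\R^n\setminus\{0\}$,
\[
\int_{S^{n-1}}|z-(z\cdot e)e|^{2-n}\dd e=|z|^{2-n}|\Sigma|\int_0^\pi(\sin\theta)^{2-n}(\sin\theta)^{n-2}\dd\theta=\pi|\Sigma||z|^{2-n}.
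\]
By \eqref{eq:energy} and Fubini's theorem, almost every choice $e$ of the $x_1$-axis therefore gives
\[
I_l:=\int_{K_l}\int_{K_l}|x'-y'|^{2-n}\dd m(x)\dd m(y)<\infty\quad\text{for all }l.
\]
We fix such a choice and set $L:=\chi_{K_l}U_\tau$. The operator $LL^*$ has the kernel $\int_\Sigma e^{i\tau\omega\cdot(x'-y')}\dd\omega$ on $K_l\times K_l$. By the decay of the Fourier transform of the sphere, its modulus is at most $C(\tau|x'-y'|)^{-(n-2)/2}$. Hence
\[
\|L^*L\|_\HS^2=\|LL^*\|_\HS^2\leq C\tau^{2-n}I_l,
\]
and
\[
\|LP_\tau\|_\HS^2=\tr(P_\tau L^*L)\leq(\rank P_\tau)^{1/2}\|L^*L\|_\HS\to0 .
\]
Together with \eqref{eq:UHS} for the complement of $K_l$, this shows that
\[
\limsup_{\tau\to\infty}\|U_\tau P_\tau\|_\HS^2\leq|\Sigma|/l\quad\text{for every }l.\qedhere
\]
\end{proof}

\section{Partial data}\label{sec:partial}

\begin{proof}[Proof of Theorem \ref{th:partial}]
We first pass to potentials on $Q$ that are even in the last variable. There is a conformal map $\psi$ that takes $\mathcal H$ onto $\{x_n>0\}$ and $\overline\Omega$ into $B$. For a half-space, it is a similarity. For a ball, it is an inversion about a point of $\partial\mathcal H\setminus\overline\Omega$, followed by a similarity.

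Let $B^+:=B\cap\{x_n>0\}$, $B^0:=B\cap\{x_n=0\}$ and $\mathcal O:=\psi^{-1}(B)$, so that $\mathcal D=\psi^{-1}(B^+)$. We extend $q_j$ by zero and use the Kelvin transform
\[
u=|\det\psi'|^{\frac{n-2}{2n}}\,\tilde u\circ\psi,\qquad q_j=|\det\psi'|^{\frac2n}\,\tilde q_j\circ\psi .
\]
A change of variables and an integration by parts give, for test functions $v$,
\[
\int_{\mathcal D}\big(\nabla u\cdot\nabla\bar v+q_ju\bar v\big)\dd x
=\int_{B^+}\big(\nabla\tilde u\cdot\nabla\bar{\tilde v}+\tilde q_j\tilde u\bar{\tilde v}\big)\dd x+\int_{B^0}\kappa\,\tilde u\bar{\tilde v}\dd s .
\]
Here $\kappa$ is a bounded real function that depends only on $\psi$ and vanishes for a similarity. Extend $\tilde q_j$ evenly in $x_n$, and set
\[
\mu_j:=\tilde q_j\dd x+2\kappa\dd s|_{B^0}.
\]
The Kelvin transform on $\Omega$ and the surface term change the two sides of \eqref{eq:garding} only by terms of size $O(\|\nabla\tilde u\|\|\tilde u\|+\|\tilde u\|^2)$. Hence $\mu_1$ and $\mu_2$ are potentials on $Q$.

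The even solutions for $\mu_j$ in $B$ correspond exactly to the $q_j$-solutions in $\mathcal D$. By Lemma \ref{lem:gluing2}, we can replace an even $u_1\in\mathcal S(\mu_1)$, subject to finitely many linear conditions, by an element of $\mathcal S(\mu_2)$ that differs from $u_1$ only on a compact subset of $B$. So the conclusion of Lemma \ref{lem:gluing} holds for the even elements of $\mathcal S(\mu_1)$.

We now repeat the proof of Theorem \ref{th:main} for $\mu_1,\mu_2$, without rotating the coordinates and with the following changes. Write $x'=(x'',x_n)$ and $\omega=(\omega'',\omega_n)$. We replace $\Sigma$ by $\Sigma_+:=\{\omega\in\Sigma:\omega_n>\frac12\}$ and \eqref{eq:U} by
\[
U_\tau\varphi(x):=\int_{\Sigma_+}\big(1+e^{-2i\tau\omega_nx_n}\big)e^{i\tau\omega\cdot x'}\varphi(\omega)\dd\omega .
\]
This function is even in $x_n$, $e^{\tau x_1}U_\tau\varphi$ is harmonic, and $\|\chi_EU_\tau\|_\HS^2\leq4|\Sigma|m(E)$.

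In Step 1, we replace $R^1_\tau h$ by its even part. Since $b_\tau$, $V_{\mu_1}$ and $\mu_1$ are invariant under the reflection, parts (a) and (b) of Lemma \ref{lem:cgo} remain true for even $h$. Part (c) is only used for $\mu_2$. Now $u_1$ is even, and Steps 1 and 2 go through.

In Step 3, we need a substitute for L em\-ma\-free rotation, that is, for Lemma \ref{lem:herglotz} in the fixed coordinates. On $\Sigma_+$, we have $\mathrm d\omega=\mathrm d\omega''/\omega_n\leq2\dd\omega''$. Plancherel's theorem gives
\[
\int_{\R^{n-2}}|U_\tau\varphi(x_1,x'',x_n)|^2\dd x''\leq C\tau^{2-n}\|\varphi\|_{L^2(\Sigma_+)}^2\quad\text{for all }x_1,x_n .
\]
For $t\geq1$, we split $\tilde q_j$ at the height $t$. For $U_\tau:L^2(\Sigma_+)\to L^2(|\mu_j|)$, this yields
\[
\|U_\tau P_\tau\|_\HS^2\leq Ct\,\tau^{2-n}\rank P_\tau+C\int_{\{|\tilde q_j|>t\}}|\tilde q_j|\dd x .
\]
Letting $\tau\to\infty$ and then $t\to\infty$, we obtain the conclusion of Lemma \ref{lem:herglotz}.

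Finally, the trace \eqref{eq:trace} contains the additional term
\[
\int_{\Sigma_+}\beta(\omega)\int_Be^{-2i\tau\omega_nx_n}e^{(\tau-|\tau\omega+\xi|)x_1-i\xi\cdot x'}(\tilde q_1-\tilde q_2)\dd x\dd\omega .
\]
It tends to zero by the Riemann--Lebesgue lemma and dominated convergence. Thus $\Phi(\omega\cdot\xi,\xi)=0$ for all $\omega\in\Sigma_+$. For $\xi\neq0$, these values $\omega\cdot\xi$ still fill an interval of positive length. As before, $\mu_1=\mu_2$, and so $q_1=q_2$.
\end{proof}

For an arbitrary domain and an arbitrary boundary part, a well-known unique continuation argument (cf.\ Ammari and Uhlmann \cite{AU}) gives the following consequence of Theorem \ref{th:L1}.

\begin{corollary}\label{cor:collar}
Let $V\supset\partial\Omega$ be an open set such that $\Omega\cap V$ is connected, and let $q_1,q_2\in L^1_+(\Omega)$ be equal and bounded on $\Omega\cap V$. If $\Lambda_\Gamma(q_1)=\Lambda_\Gamma(q_2)$ for some non-empty relatively open $\Gamma\subseteq\partial\Omega$, then $q_1=q_2$.
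\end{corollary}

\begin{proof}
Let $A:=\Lambda(q_1)-\Lambda(q_2)$ and $g\in L^2(\partial\Omega)$. The function $u^{(g)}_{q_1}-u^{(g)}_{q_2}$ solves a Schr\"odinger equation with bounded potential in $\Omega\cap V$ and has zero Neumann data. If $Ag$ vanishes on $\Gamma$, this function can be extended by zero across a part of $\Gamma$, so it vanishes in $\Omega\cap V$ by unique continuation. Hence $Ag|_\Gamma=0$ implies $Ag=0$.

By assumption, this applies to all $g\in L^2(\Gamma)$. Since $A$ is self-adjoint, it follows that $Ag|_\Gamma=0$ for all $g\in L^2(\partial\Omega)$. Thus $A=0$, and Theorem \ref{th:L1} applies.
\end{proof}

\end{document}
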